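\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{conjecture}{Conjecture}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Irr}{{\rm Irr}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\sgn}{{\rm sgn}}
\newcommand{\SSS}{\mathsf{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\numberwithin{equation}{section}

\begin{document}

\title{Representation growth of Fuchsian groups over arbitrary finite fields}
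\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Larsen, Taylor, and Tiep that, for a cocompact oriented Fuchsian group $\Gamma$, one has $|\Hom(\Gamma,\GL_n(q))|\sim c_{q,n}q^{(1-\chi(\Gamma))n^2}$, where $c_{q,n}$ is periodic in $n$ and is essentially a value of a modular form. The result holds for every $\Gamma$ and every $q$, including the case, excluded from the conjecture, in which the characteristic divides the order of a torsion element. We determine the exact order of the contribution of the non-linear characters, and the dimension of $\Hom(\Gamma,\GL_n)$ for large $n$ in all characteristics. We also give an asymptotic formula for the number of homomorphisms from $\Gamma$ to any finite quasisimple classical group of large rank.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All Fuchsian groups in this paper are cocompact and, except in Theorem~\ref{Classical}, oriented. Such a group $\Gamma$ has generators $x_1,y_1,\ldots,x_g,y_g,z_1,\ldots,z_r$ and defining relations
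$$z_1^{a_1}=\cdots=z_r^{a_r}=[x_1,y_1]\cdots[x_g,y_g]z_1\cdots z_r=1,$$
where $a_i\ge2$ and
$$\kappa:=-\chi(\Gamma)=2g-2+\sum_{i=1}^r\Bigl(1-\frac1{a_i}\Bigr)>0.$$
We write $A$ for the least common multiple of the $a_i$, with $A=1$ if $r=0$.

For a finite group $H$ and a character $\chi$ of $H$, let $\nu_a(\chi)$ be the sum of $\chi(t)$ over the solutions of $t^a=1$, and let $j_a(H)$ be the number of these solutions. The formula of Frobenius and Hurwitz \cite[Proposition 3.2]{LiSh1} reads
\begin{equation}\label{Hurwitz}
|\Hom(\Gamma,H)|=|H|^{2g-1}\sum_{\chi\in\Irr(H)}\frac{\nu_{a_1}(\chi)\cdots\nu_{a_r}(\chi)}{\chi(1)^{2g+r-2}}.
\end{equation}
Larsen, Taylor, and Tiep studied this sum for $H=\GL_n(q)$, with $q$ fixed and $n\to\infty$, and made the following prediction.

\begin{conjecture}[{\cite[Conjecture 1]{LTT}}]\label{Form}
If $q$ is prime to $A$, then $|\Hom(\Gamma,\GL_n(q))|\sim c_{q,n}q^{(1+\kappa)n^2}$, where $c_{q,n}>0$ has period $2A$ in $n$. Moreover, $c_{q,n}=(q-1)q^ef(\frac{i\log q}{2\pi})$, where the rational number $e$ and the modular form $f$ depend periodically on $q$ and $n$. The form $f$ has half-integral weight and integer Fourier coefficients, and has no poles in the upper half plane.
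\end{conjecture}

When $g\ge2$, the bound $|\chi(t)|\le\chi(1)$ is enough to discard the non-linear characters in \eqref{Hurwitz}, and Liebeck and Shalev \cite{LiSh1} used it to count homomorphisms to general linear and quasisimple groups. Genus $0$ and $1$ require cancellation. Liebeck, Shalev, and Tiep \cite{LST} obtained estimates there from the character bounds of \cite{BLST}, for $q$ large compared with $n$ and subject to congruence conditions. The closest earlier result is \cite[Theorem A]{LTT}. It proves Conjecture~\ref{Form} when $q$ is sufficiently large and $\Gamma$ lies outside an explicit finite list, which includes the triangle group of type $(2,3,7)$.

Our main theorem removes both restrictions. It also removes the hypothesis that $q$ is prime to $A$. In Theorems~\ref{Main} and~\ref{Roots}, the constants $C$ and $n_0$ and those implied by $O(\cdot)$ depend only on $\Gamma$.

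\begin{theorema}\label{Main}
Let $\Gamma$ be any Fuchsian group and $q$ any power of a prime $p$. Let $b_i$ be the largest power of $p$ dividing $a_i$, and put
$$e:=\frac{2g+r-1}{24}-\sum_{i=1}^r\frac{a_i}{8(b_i+2)}.$$
There is a modular form $f$ of weight $g-\frac12$ with integer Fourier coefficients, depending only on $\Gamma$, $q\bmod A$, and $n\bmod 2A$, such that $c_{q,n}:=(q-1)q^ef(\frac{i\log q}{2\pi})$ is positive and, for $n\ge n_0$,
$$|\Hom(\Gamma,\GL_n(q))|=\bigl(1+O(q^{C-n\min(\kappa,1/A)})\bigr)\,c_{q,n}\,q^{(1+\kappa)n^2}.$$
In particular, Conjecture~\ref{Form} is true.
\end{theorema}

For $q$ prime to $A$, the form $f$ is made from theta series and eta functions, as in \cite{LTT}. When $p$ divides $a_i$, a new ingredient appears: the string functions of the affine Lie algebra $A_1^{(1)}$ at level $b_i$.

Let $J_{q,n}$ be the number of tuples $(t_1,\ldots,t_r)$ in $\GL_n(q)$ with $t_i^{a_i}=1$ and $\prod_i\det t_i=1$. Theorem~\ref{Main} rests on the following strengthening of \cite[Theorem B]{LTT}.

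\begin{theorema}\label{Roots}
For every Fuchsian group $\Gamma$, every $q$, and every $n\ge n_0$,
$$|\Hom(\Gamma,\GL_n(q))|=(1+\rho_{q,n})(q-1)J_{q,n}|\GL_n(q)|^{2g-1},\qquad \rho_{q,n}=O(q^{C-\kappa n}).$$
The exponent $\kappa$ is optimal: for fixed $q$ and all large $n$, the number $q^{\kappa n}\rho_{q,n}$ lies between two positive constants.
\end{theorema}

For a field $K$, put $\sigma:=-1$ if $K$ does not have characteristic $2$, every even $a_i$ divides $n$, and $\sum_{a_i\text{ even}}n/a_i$ is odd. Put $\sigma:=1$ otherwise. Braces denote fractional parts. The next result extends \cite[Theorem C]{LTT} to all $\Gamma$ and all characteristics, with an explicit range of $n$.

\begin{theorema}\label{Dimension}
For every Fuchsian group $\Gamma$, every field $K$, and every $n>1+(12+\sum_ia_i)/4\kappa$,
$$\dim\Hom(\Gamma,\GL_{n,K})=\sigma+(1+\kappa)n^2-\sum_{i=1}^ra_i\Bigl\{\frac n{a_i}\Bigr\}\Bigl\{-\frac n{a_i}\Bigr\}.$$
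\end{theorema}

Our last theorem concerns the other classical groups. For $g\ge2$ (or $g\ge3$ in the non-oriented case) it is due to Liebeck and Shalev \cite{LiSh1}.

\begin{theorema}\label{Classical}
Let $\Gamma$ be any Fuchsian group and $H$ a finite quasisimple classical group. As the rank of $H$ tends to infinity, uniformly in the field of definition,
$$|\Hom(\Gamma,H)|=(1+o(1))\,|H|^{2g-1}\prod_{i=1}^rj_{a_i}(H)=|H|^{1+\kappa+o(1)}.$$
The same holds for non-oriented $\Gamma$, with $2g$ replaced by $g$ here and in the definition of $\kappa$.
\end{theorema}

We do not identify modular forms for the groups in Theorem~\ref{Classical}, and we do not address the conjecture of \cite{LiSh1} that almost all of these homomorphisms are surjective.

The key to the first three theorems is Theorem~\ref{bound}. It implies that if $t\in\GL_n(q)$ satisfies $t^a=1$ and has a centralizer of dimension $n^2/a+\delta$, then
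\begin{equation}\label{intro bound}
|\chi(t)|\le q^{\delta/2}\chi(1)^{1/a+O(a/n)}
\end{equation}
for every irreducible $\chi$. The class of $t$ has size about $q^{(1-1/a)n^2-\delta}$, which more than compensates for the factor $q^{\delta/2}$. So the exponent $1/a$ is available on average over all solutions of $t^a=1$. It was known for certain semisimple elements, with a constant depending on $n$ \cite[Proposition 3.1]{LST}, and for symmetric groups it goes back to Fomin and Lulov \cite{FL}; see also \cite{MSP}. Theorem~\ref{Classical} is proved by a separate argument in Section~\ref{classical section}.

By a \emph{modular form of weight} $k\in\frac12\Z$ we mean a holomorphic function $f(\tau)$ on the upper half plane such that $f/\eta^{2k}$ is invariant under a congruence subgroup and meromorphic at the cusps. Here $\eta$ is the Dedekind function, and Fourier expansions may involve fractional powers of $e^{2\pi i\tau}$. These forms make up a graded ring, stable under $\tau\mapsto d\tau$ for positive integers $d$. The theta series of a rational coset of a positive definite rational lattice of rank $m$ is such a form, of weight $m/2$.

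\section{A character bound for $\GL_n(q)$}

Let $G=\GL_n(q)$, $x=1/q$, and $(x)_m=\prod_{i=1}^m(1-x^i)$. We often use the fact that $\frac14<(x)_m\le1$ for $0\le m\le\infty$. We also use, for $y\in\mathbb R^a$, the estimate
\begin{equation}\label{Gauss}
\sum_{m\in\Z^a}q^{-|m-y|^2/2}\le\Bigl(1+\int_{\mathbb R}2^{-u^2/2}\,du\Bigr)^a<5^a.
\end{equation}

\subsection{Classes and characters}
For $t\in G$ and $\beta\in\overline{\F}_q^\times$, let $\mu^\beta$ be the partition formed by the sizes of the Jordan blocks of $t$ with eigenvalue $\beta$. It depends only on the Frobenius orbit $[\beta]$, whose size we denote by $d(\beta)$. The \emph{columns} of $t$ are the column lengths of all the $\mu^\beta$, as $\beta$ runs over $\overline{\F}_q^\times$. Their sum is $n$, their number is the degree of the minimal polynomial of $t$, and the sum of their squares is the dimension of the centralizer of $t$.

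By Green's theorem \cite{Gr}, \cite[Chapter IV]{Mac}, the irreducible characters $\chi$ are labeled by the Frobenius-invariant families of partitions $(\lambda^\alpha)_{\alpha\in\overline{\F}_q^\times}$ of total size $n$. We normalize the labels so that the trivial character has a single row. The \emph{shape} of $\chi$ is the partition $\lambda=(\lambda_1\ge\cdots\ge\lambda_\ell>0)$ of $n$ formed by the parts of all the $\lambda^\alpha$. Put
$$D=D(\lambda):=\frac12\Bigl(n^2-\sum_j\lambda_j^2\Bigr).$$

\begin{lem}\label{shapes}
\begin{enumerate}[\rm(i)]
\item A character of shape $\lambda$ has degree at least $q^D/4$.
\item There are at most $q^\ell$ characters of shape $\lambda$.
\item We have $D\ge(\ell-1)(n-\ell/2)$. If $j=n-\lambda_1$, then $D\ge j(n-j)$ and $D\ge nj/2$.
\end{enumerate}
\end{lem}

\begin{proof}
Green's degree formula can be written
$$\chi(1)=q^D(x)_n\prod_{[\alpha]}\prod_h(1-x^{d(\alpha)h})^{-1},$$
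where $h$ runs over the hook lengths of $\lambda^\alpha$. This gives (i). If $k$ occurs $m_k$ times in $\lambda$, then the $\alpha$ from which these parts come are the roots of a monic polynomial of degree $m_k$ over $\F_q$. These polynomials determine $\chi$, whence (ii). For (iii), the hook maximizes $\sum\lambda_i^2$ among partitions with $\ell$ parts, and $\sum\lambda_i^2\le\min(\lambda_1^2+j^2,\,n\lambda_1)$.
\end{proof}

The characters of shape $(n)$ are the $q-1$ characters $\omega\circ\det$.

\subsection{Invariant flags}
The following is a weak form of Birkhoff's formula for the number of submodules of given type. We use $q$-multinomial coefficients, and primes denote transposed partitions.

\begin{lem}\label{flags}
Let $u$ be a unipotent operator of Jordan type $\mu$ on an $\F_q$-space $V$. The number of $u$-stable flags $0=V_0\subseteq\cdots\subseteq V_\ell=V$ with $\dim V_j/V_{j-1}=n_j$ is at most
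$$\sum_{(m_{ij})}\prod_i\binom{\mu'_i}{m_{i1},\ldots,m_{i\ell}}_q,$$
the sum being over non-negative integer matrices with row sums $\mu'_i$ and column sums $n_j$.
\end{lem}

\begin{proof}
Put $N=u-1$. We first count stable subspaces $U$ of type $\nu$, by choosing $U_i=N^iU$ for decreasing $i$. Given $U_i$, the quotient $U_{i-1}/U_i$ is a $\nu'_i$-dimensional subspace of $(N^{-1}U_i\cap N^{i-1}V)/U_i$. Since $U_i\subseteq N^iV$, the latter space has dimension $\dim(\ker N\cap N^{i-1}V)=\mu'_i$. So there are at most $\prod_i\binom{\mu'_i}{\nu'_i}_q$ such subspaces.

For a stable flag, let $m_{ij}$ be the increase in $\dim(\ker N\cap N^{i-1}V_j)$ from $j-1$ to $j$. This matrix has the stated row and column sums, and it determines the type of each $V_j$. Choose $V_{\ell-1},\ldots,V_1$ in turn and multiply the resulting bounds.
\end{proof}

The next result bounds an arbitrary character value by a sum of the same kind.

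\begin{prop}\label{matrix bound}
If $\chi\in\Irr(G)$ has shape $\lambda$ and $t\in G$ has columns $c_1,c_2,\ldots$, then
$$|\chi(t)|\le\sum_{(m_{ij})}\prod_i\binom{c_i}{m_{i1},\ldots,m_{i\ell}}_q,$$
the sum being over non-negative integer matrices with row sums $c_i$ and column sums $\lambda_j$.
\end{prop}

\begin{proof}
Let $W=\SSS_n$. For $w\in W$ let
$$T_w=\{v\in(\overline{\F}_q^\times)^n\mid v_{w(i)}=v_i^q\text{ for all }i\}.$$
This is a maximal torus of $G$ of type $w$, and we write $R_w(\theta)$ for its Deligne--Lusztig characters. We recall three standard facts.

(a) Divide $\{1,\ldots,n\}$ into blocks of sizes $|\lambda^\alpha|$, with Young subgroup $Y$. Choose $w_1\in W$ taking the block of each $\alpha$ to that of $\alpha^q$. Let $E$ be an extension to $Y\langle w_1\rangle$ of the outer tensor product of the Specht modules $S^{\lambda^\alpha}$. Then, up to a root of unity,
\begin{equation}\label{LS}
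\chi=\frac1{|Y|}\sum_{w\in Yw_1}\tr(w,E)\,R_w(\theta)
\end{equation}
\cite[Theorem 3.2]{LuSr}. Here $\theta(v)$ is a fixed linear character evaluated at the products of the coordinates of $v$ over the blocks. In particular, $\theta(v)$ does not depend on the choice of $w\in Yw_1$ with $v\in T_w$.

(b) For each partition $\mu$ of $m$ there is a graded $\SSS_m$-module $H^\mu$ such that the Green function of $\GL_m(q)$ of type $w$ takes the value $\sum_kq^k\tr(w,H^\mu_k)$ at a unipotent element $u$ of type $\mu$ \cite[III.6--7]{Mac}. The average of $R_w(1)$ over a Young subgroup $Y'$ is the permutation character on flags of the corresponding type. Hence $\sum_kq^k\dim(H_k^\mu)^{Y'}$ is the number of $u$-stable flags of this type.

(c) Let $\Omega$ be the set of orderings $v$ of the eigenvalues of $t$. For $v\in\Omega$ put $I_\beta=\{i\mid v_i=\beta\}$ and $H(v)=\bigotimes_\beta H^{\mu^\beta}$. The permutations carrying each $I_\beta$ onto some $I_\gamma$ with $\mu^\gamma=\mu^\beta$ form a product of wreath products, which acts on $H(v)$. If $v\in T_w$, then $w(I_\beta)=I_{\beta^q}$, and
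$$\sum_kq^k\tr(w,H(v)_k)=\prod_{[\beta]}\sum_kq^{d(\beta)k}\tr\bigl(w^{d(\beta)}|_{I_\beta},H_k^{\mu^\beta}\bigr).$$
The right side is the value at the unipotent part of $t$ of a Green function of the centralizer $\prod_{[\beta]}\GL_{|\mu^\beta|}(q^{d(\beta)})$ of the semisimple part. The character formula \cite[Theorem 4.2]{DL} therefore becomes
\begin{equation}\label{DL}
R_w(\theta)(t)=\sum_{v\in\Omega\cap T_w}\theta(v)\sum_kq^k\tr(w,H(v)_k).
\end{equation}

Substitute \eqref{DL} into \eqref{LS} and fix $v$. The elements $w\in Yw_1$ with $v\in T_w$, if there are any, form a coset $Y_vw_v$ of the stabilizer $Y_v$. The sum over this coset of the traces on $E\otimes H(v)_k$ is $|Y_v|$ times the trace of $w_v$ composed with the orthogonal projection onto the $Y_v$-invariants. As $w_v$ is unitary,
$$|\chi(t)|\le\sum_kq^k\sum_{v\in\Omega}\frac{|Y_v|}{|Y|}\dim(E\otimes H(v)_k)^{Y_v}=\sum_kq^k\dim(E\otimes M_k)^Y,$$
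where $M=\bigoplus_{v\in\Omega}H(v)$ is the $W$-module induced from any one $H(v)$.

The rows of the $\lambda^\alpha$ define a Young subgroup $\SSS_\lambda\le Y$. The $Y$-module $E$ is self-dual, irreducible, and has a non-zero $\SSS_\lambda$-fixed vector. By Frobenius reciprocity, $\dim(E\otimes M_k)^Y\le\dim M_k^{\SSS_\lambda}$.

The $\SSS_\lambda$-orbits on $\Omega$ correspond to the non-negative integer matrices $(n_{\beta j})$ with row sums $|\mu^\beta|$ and column sums $\lambda_j$. By (b), the contribution of such an orbit to $\sum_kq^k\dim M_k^{\SSS_\lambda}$ is a product over all eigenvalues $\beta$. The factor for $\beta$ is the number of flags of type $(n_{\beta1},\ldots,n_{\beta\ell})$ over $\F_q$ stable under a unipotent element of type $\mu^\beta$. Lemma~\ref{flags}, applied to each factor, completes the proof.
\end{proof}

\subsection{The main estimate}

\begin{theorem}\label{bound}
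Suppose that the minimal polynomial of $t\in\GL_n(q)$ has degree at most $a$, and write the dimension of its centralizer as $n^2/a+\delta$. Then every irreducible character $\chi$ of shape $\lambda$ satisfies
$$|\chi(t)|\le20^{a(\ell-1)}q^{\delta/2+D/a}.$$
\end{theorem}

\begin{proof}
Adding zeros, we may suppose that $t$ has exactly $a$ columns. We have
$$\binom{c}{m_1,\ldots,m_\ell}_q=q^{(c^2-\sum m_j^2)/2}\frac{(x)_c}{\prod_j(x)_{m_j}}\le4^{\ell-1}q^{(c^2-\sum m_j^2)/2}.$$
For a matrix as in Proposition~\ref{matrix bound}, $\sum_im_{ij}^2=\lambda_j^2/a+\sum_i(m_{ij}-\lambda_j/a)^2$, so
$$\frac12\Bigl(\sum_ic_i^2-\sum_{i,j}m_{ij}^2\Bigr)=\frac\delta2+\frac Da-\frac12\sum_{i,j}\Bigl(m_{ij}-\frac{\lambda_j}a\Bigr)^2.$$
The first column of the matrix is determined by the others. Discard its contribution to the last sum, and apply \eqref{Gauss} to each of the remaining $\ell-1$ columns.
\end{proof}

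Since $D\ge(\ell-1)n/2$ and $q^D\le4\chi(1)$, this implies \eqref{intro bound}.

\section{Asymptotics of $j_a(\GL_n(q))$}\label{torsion}

In this section implied constants depend only on $a$. Write $a=a'b$, where $b$ is a power of $p$ and $p\nmid a'$. The letters $\beta$ and $\zeta$ denote $a'$th roots of unity in $\overline{\F}_q$.

An \emph{array} is a family $c=(c_{\beta,k})_{\beta,\,1\le k\le b}$ of $a$ integers with sum $n$ such that $c_{\beta,1}\ge\cdots\ge c_{\beta,b}$ and $c_{\beta^q,k}=c_{\beta,k}$. Since $X^a-1=\prod_\beta(X-\beta)^b$, taking columns gives a bijection from the classes of solutions of $t^a=1$ to the non-negative arrays. Put
$$N_\beta=\sum_kc_{\beta,k},\quad m_{\beta,k}=c_{\beta,k}-c_{\beta,k+1}\ \ (k<b),\quad\det c=\prod_\beta\beta^{N_\beta},\quad\delta(c)=\sum_{\beta,k}\Bigl(c_{\beta,k}-\frac na\Bigr)^2.$$
If $t$ has array $c$, then $\det t=\det c$, and $\delta(c)$ is the number $\delta$ of Theorem~\ref{bound}. The centralizer of $t$ in $G$ has order \cite[IV.2]{Mac}
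\begin{equation}\label{centralizer}
q^{n^2/a+\delta(c)}\prod_{[\beta]}\Bigl((x^{d(\beta)})_{c_{\beta,b}}\prod_{k<b}(x^{d(\beta)})_{m_{\beta,k}}\Bigr).
\end{equation}
There are at most $a$ factors $(\cdot)_m$ here, so
\begin{equation}\label{class size}
\tfrac14q^{(1-1/a)n^2-\delta(c)}\le|t^G|\le4^aq^{(1-1/a)n^2-\delta(c)}.
\end{equation}

Let $c^\circ$ be the array all of whose entries are $2\lfloor n/2a\rfloor$, except for $c^\circ_{1,1}$, which absorbs the remainder. Then
\begin{equation}\label{standard}
\det c^\circ=1,\qquad\delta(c^\circ)\le4a^2,\qquad c^\circ_{1,1}\ge n/a.
\end{equation}

Let $j_{a,\zeta}$ be the number of $t\in G$ with $t^a=1$ and $\det t=\zeta$. Define
$$\Xi_{a,\zeta}:=\sum_{\det c=\zeta}x^{\delta(c)}\prod_{[\beta]}\Bigl((x^{d(\beta)})_\infty\prod_{k<b}(x^{d(\beta)})_{m_{\beta,k}}\Bigr)^{-1},$$
where arrays with negative entries are included. By \eqref{Gauss}, $\Xi_{a,\zeta}=O(1)$.

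\begin{prop}\label{j asymptotic}
We have $j_{a,\zeta}=|G|\,q^{-n^2/a}\bigl(\Xi_{a,\zeta}+O(q^{1/2-n/a})\bigr)$.
\end{prop}

\begin{proof}
The quotient $j_{a,\zeta}/|G|$ is the sum of the reciprocals of \eqref{centralizer} over the non-negative arrays of determinant $\zeta$. Let $\min c$ be the least entry of $c$. Replacing each $c_{\beta,b}$ by $\infty$ in \eqref{centralizer} changes the corresponding term of $q^{n^2/a}j_{a,\zeta}/|G|$ by $O(q^{-\delta(c)-\min c})$. The term of $\Xi_{a,\zeta}$ belonging to an array with a negative entry satisfies the same bound. Now
$$\min c\ge\frac na-\sqrt{\delta(c)}\ge\frac na-\frac{1+\delta(c)}2,$$
and the proposition follows from \eqref{Gauss}.
\end{proof}

For $m=(m_1,\ldots,m_{b-1})$, put
$$P(m)=\sum_{k,l=1}^{b-1}\Bigl(\min(k,l)-\frac{kl}b\Bigr)m_km_l.$$
This is the quadratic form of the inverse Cartan matrix of type $A_{b-1}$. For $N\in\Z$ and $y=e^{2\pi i\tau}$, define
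\begin{equation}\label{string}
\mathsf c_{b,N}(\tau):=\frac{y^{-b/(8(b+2))}}{(y)_\infty}\sum_{\substack{m_1,\ldots,m_{b-1}\ge0\\ \sum km_k\equiv N\ (\mathrm{mod}\ b)}}\frac{y^{P(m)}}{(y)_{m_1}\cdots(y)_{m_{b-1}}}.
\end{equation}
Thus $\mathsf c_{1,N}=1/\eta$. Lepowsky and Primc \cite{LP} proved that the series \eqref{string} are the string functions of the integrable $A_1^{(1)}$-module of highest weight $b\Lambda_0$; see also \cite{SW}. Kac and Peterson \cite{KP} proved that $\eta^3$ times any such string function is a holomorphic form of weight $1$ for a congruence subgroup. Hence $\mathsf c_{b,N}$ is a modular form of weight $-\frac12$.

The case $b=1$ of the next result is essentially in \cite[\S4]{LTT}. For $a=2$, the limiting constants were found in all characteristics by Fulman, Guralnick, and Stanton \cite{FGS}.

\begin{prop}\label{modular}
There is a modular form $\phi_{a,\zeta}$ of weight $-\frac12$ with integer Fourier coefficients such that
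$$\Xi_{a,\zeta}=q^{-a/(8(b+2))}\phi_{a,\zeta}\Bigl(\frac{i\log q}{2\pi}\Bigr).$$
If the $a'$th roots of unity are identified with $\Z/a'\Z$, then $\phi_{a,\zeta}$ depends only on $a$, $\zeta$, $q\bmod a$, and $n\bmod2a$.
\end{prop}

\begin{proof}
An array is determined by the integers $N_\beta$ and the vectors $m_\beta=(m_{\beta,k})_{k<b}$. These are constant on Frobenius orbits, and they are subject only to the conditions
$$m_{\beta,k}\ge0,\qquad\sum_{k<b}km_{\beta,k}\equiv N_\beta\pmod b,\qquad\sum_\beta N_\beta=n.$$
We have $\sum_kc_{\beta,k}^2=N_\beta^2/b+P(m_\beta)$, and therefore
$$\delta(c)=\frac1b\sum_\beta\Bigl(N_\beta-\frac n{a'}\Bigr)^2+\sum_{[\beta]}d(\beta)P(m_\beta).$$
Sum over the $m_\beta$ first, and use $\sum_{[\beta]}d(\beta)=a'$. This gives the required identity, with
$$\phi_{a,\zeta}(\tau)=\sum_{(N_\beta)}y^{\frac1b\sum_\beta(N_\beta-n/a')^2}\prod_{[\beta]}\mathsf c_{b,N_\beta}(d(\beta)\tau).$$
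The sum is over the Frobenius-invariant integer vectors with $\sum N_\beta=n$ and $\prod\beta^{N_\beta}=\zeta$.

Let $s$ be the number of Frobenius orbits. Fix the residues of the $N_\beta$ modulo $b$. The product of string functions is then fixed, and has weight $-s/2$. The vectors $(N_\beta-n/a')$, if there are any, form a rational coset of a lattice of rank $s-1$ in the real span of that lattice. They contribute a theta series of weight $(s-1)/2$. So $\phi_{a,\zeta}$ is a finite sum of forms of weight $-\frac12$ with integer coefficients.

The residue of $q$ modulo $a$ determines $b$ and the Frobenius orbits. Finally, adding $2$ to every entry of an array replaces $n$ by $n+2a$ and preserves $\delta(c)$, $\det c$, and the $m_\beta$.
\end{proof}

\section{Counting representations in $\GL_n(q)$}

In this section implied constants depend only on $\Gamma$ unless we say otherwise. Let $\Sigma_\lambda$ be the contribution to \eqref{Hurwitz}, for $H=G=\GL_n(q)$, of the characters of shape $\lambda$. By orthogonality of the characters of $\F_q^\times$,
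\begin{equation}\label{linear}
\Sigma_{(n)}=(q-1)J_{q,n}|G|^{2g-1}.
\end{equation}

\begin{prop}\label{shape sum}
Put $B=20^{a_1+\cdots+a_r}$. For all $n$, $q$, and $\lambda$,
$$\Sigma_\lambda=O\bigl((Bq)^\ell q^{(1+\kappa)n^2-\kappa D}\bigr).$$
There exists $n_0$ such that for all $n\ge n_0$ and all $q$,
$$\Sigma_{(n-1,1)}=O\bigl(q^{(1+\kappa)n^2+2-\kappa(n-1)}\bigr),\qquad\sum_{\lambda_1\le n-2}|\Sigma_\lambda|=O\bigl(q^{(1+\kappa)n^2-5\kappa n/4}\bigr).$$
\end{prop}

\begin{proof}
Let $\chi$ have shape $\lambda$. Theorem~\ref{bound}, \eqref{class size}, and \eqref{Gauss} give
$$|\nu_a(\chi)|\le4^a20^{a(\ell-1)}q^{(1-1/a)n^2+D/a}\sum_cq^{-\delta(c)/2}\le20^{a\ell}q^{(1-1/a)n^2+D/a}.$$
Insert this in \eqref{Hurwitz}. Since $2g+r-2>0$, parts (i) and (ii) of Lemma~\ref{shapes} yield the first assertion. The second is the case $\ell=2$, $D=n-1$.

Now let $j=n-\lambda_1\ge2$ and $n\ge8$. There are at most $2^j$ shapes with a given $j$, and they have $\ell\le2j$. By Lemma~\ref{shapes}(iii), $D\ge\max(3n/2,nj/2)\ge5n/4+nj/12$. Hence
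$$\sum_{\lambda_1\le n-2}(Bq)^\ell q^{-\kappa D}\le q^{-5\kappa n/4}\sum_{j\ge2}\bigl(2B^2q^{2-\kappa n/12}\bigr)^j.$$
For $n$ large in terms of $\Gamma$, the expression in parentheses is at most $\frac12$ for every $q\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Roots}]
Taking each $t_i$ in the class with array $c^\circ$, and using \eqref{class size} and \eqref{standard}, we see that $\Sigma_{(n)}$ is at least a positive constant times $q^{(1+\kappa)n^2-4\sum a_i^2}$. The bound on $\rho_{q,n}$ follows from \eqref{linear} and Proposition~\ref{shape sum}.

For the second assertion, fix $q$ and allow constants to depend on it. Then $\Sigma_{(n)}\asymp q^{(1+\kappa)n^2}$. By Proposition~\ref{shape sum}, it is enough to bound $\Sigma_{(n-1,1)}$ below by a positive multiple of $q^{(1+\kappa)n^2-\kappa n}$ for large $n$.

For $n\ge3$, the characters of shape $(n-1,1)$ are the $(q-1)^2$ distinct characters $(\omega\circ\det)\pi_\psi$, where $\omega,\psi\in\Irr(\F_q^\times)$. Here $\pi_\psi$ is induced from the character of the stabilizer of a line given by $\psi$, with the trivial constituent removed when $\psi=1$. Writing $k_\xi(t)=\dim\ker(t-\xi)$, we have
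$$\pi_\psi(t)=\frac1{q-1}\sum_{\xi\in\F_q^\times}\psi(\xi)q^{k_\xi(t)}+O(1),\qquad\pi_\psi(1)=\frac{q^n}{q-1}+O(1).$$
If $t^a=1$ and $t$ has array $c$, then $k_\xi(t)\le n/a+\sqrt{\delta(c)}$. By \eqref{class size} and \eqref{Gauss},
$$\sum_{t^a=1}q^{k_\xi(t)}=O(q^{(1-1/a)n^2+n/a}),\qquad j_a(G)=O(q^{(1-1/a)n^2}).$$
So the terms $O(1)$ may be neglected. Summing over $\omega$ and $\psi$ gives
$$\Sigma_{(n-1,1)}=\frac{(q-1)^{2g}|G|^{2g-1}}{q^{(2g+r-2)n}}\sum_{(t_i)}\ \sum_{\xi_1\cdots\xi_r=1}\ \prod_{i=1}^rq^{k_{\xi_i}(t_i)}+o\bigl(q^{(1+\kappa)n^2-\kappa n}\bigr),$$
where $(t_i)$ runs over the tuples counted by $J_{q,n}$. All terms are positive. By \eqref{standard}, those in which every $\xi_i=1$ and every $t_i$ has array $c^\circ$ already give the required lower bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
We have $J_{q,n}=\sum_{\zeta_1\cdots\zeta_r=1}\prod_ij_{a_i,\zeta_i}$ and $|G|=q^{n^2}(x)_\infty(1+O(q^{-n}))$. Put
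$$c_{q,n}:=(q-1)(x)_\infty^{2g+r-1}\sum_{\zeta_1\cdots\zeta_r=1}\ \prod_{i=1}^r\Xi_{a_i,\zeta_i}.$$
By \eqref{linear} and Propositions~\ref{j asymptotic} and~\ref{shape sum},
$$q^{-(1+\kappa)n^2}|\Hom(\Gamma,G)|=c_{q,n}+O(q^{3/2-n/A})+O(q^{2-\kappa(n-1)}).$$
The series $\Xi_{a,\zeta}$ have positive terms, so \eqref{standard} shows that $c_{q,n}\ge4^{1-2g-r}q^{-4\sum a_i^2}$. This proves the asymptotic formula. Since $(x)_\infty=q^{1/24}\eta(\frac{i\log q}{2\pi})$, Proposition~\ref{modular} shows that $c_{q,n}$ has the stated form, with
$$f=\eta^{2g+r-1}\sum_{\zeta_1\cdots\zeta_r=1}\ \prod_{i=1}^r\phi_{a_i,\zeta_i}.$$
The weight of $f$ is $\frac{2g+r-1}2-\frac r2=g-\frac12$. Both $e$ and $f$ depend only on $\Gamma$, $q\bmod A$, and $n\bmod2A$.
\end{proof}

For Theorem~\ref{Dimension} we adapt the optimization in \cite[\S5]{LTT} to arbitrary characteristic.

\begin{lem}\label{optimal}
Suppose that $q\equiv1$ modulo the $p'$-part of $A$, and define $\sigma$ using $K=\F_q$. Among tuples of non-negative arrays $c^{(i)}$ for $a_1,\ldots,a_r$ with $\prod_i\det c^{(i)}=1$, the least value of $\sum_i\delta(c^{(i)})$ is
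$$\Delta:=1-\sigma+\sum_ia_i\{n/a_i\}\{-n/a_i\}.$$
\end{lem}

\begin{proof}
Frobenius invariance is now automatic. For a single $a$, the minimum of $\delta(c)$ is $a\{n/a\}\{-n/a\}$. It is attained exactly by the \emph{balanced} arrays, whose entries are $\lfloor n/a\rfloor$ or $\lceil n/a\rceil$. Any other array exceeds the minimum by at least $2$, because $\sum c_{\beta,k}^2\equiv n\pmod2$.

If $a\mid n$, there is one balanced array. Its determinant is $1$ for $p=2$ and $(-1)^{(a-1)n/a}$ for odd $p$.

If $n\equiv k\pmod a$ with $0<k<a$, then every $a'$th root of unity is the determinant of a balanced array. To see this, fix a primitive $a'$th root $\zeta$, and attach the eigenvalue $\zeta^j$ to the position $j\in\{0,\ldots,a-1\}$. Put the larger entries in a $k$-element set $I$ of positions, and sort the entries belonging to each eigenvalue. The determinant is a constant times $\zeta^{\sum I}$, and $\sum I$ takes $k(a-k)+1\ge a$ consecutive values.

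It follows that, when $\sigma=1$, there are balanced arrays with determinants $\pm1$ and product $1$. When $\sigma=-1$, the product for balanced arrays is $-1$ times a root of unity of odd order, so it is not $1$. In that case start with balanced arrays whose determinants have product $-1$. For one even $a_i$, decrease $c_{-1,b_i}$ by $1$ and increase $c_{1,1}$ by $1$. This changes the sign and increases $\delta$ by $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Dimension}]
Suppose first that $K$ has characteristic $p>0$. We may take $K=\F_p$. Fix $n$ and let $q\to\infty$ through the powers of $p$ allowed in Lemma~\ref{optimal}. By that lemma and \eqref{class size}, $\Sigma_{(n)}\asymp q^{(1+\kappa)n^2+1-\Delta}$.

Let $\lambda\ne(n)$. By Lemma~\ref{shapes}(iii), $\ell-\kappa D\le\ell-\kappa(\ell-1)(n-\ell/2)$. The right side is convex in $\ell$. It equals $2-\kappa(n-1)<0$ at $\ell=2$, and $n/2$ times this at $\ell=n$. The hypothesis on $n$ therefore gives
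$$\ell-\kappa D\le2-\kappa(n-1)<-1-\frac14\sum_ia_i\le1-\Delta.$$
By Proposition~\ref{shape sum}, $|\Hom(\Gamma,\GL_n(q))|\asymp q^{(1+\kappa)n^2+1-\Delta}$. The Lang--Weil theorem shows that the exponent is the dimension.

The scheme $\Hom(\Gamma,\GL_n)$ is of finite type over $\Z$. So its generic fiber has the same dimension as all but finitely many closed fibers, which settles characteristic $0$.
\end{proof}

\section{Counting homomorphisms to classical groups}\label{classical section}

Theorem~\ref{Classical} will follow from this estimate.

\begin{theorem}\label{average}
For $a\ge2$ and $\epsilon>0$ there exists $n_1$ such that, if $H$ is a finite quasisimple classical group of rank $n\ge n_1$, then
$$|\nu_a(\chi)|\le j_a(H)\,\chi(1)^{1/a+\epsilon}\qquad\text{for all }\chi\in\Irr(H).$$
Moreover, $j_a(H)=|H|^{1-1/a+o(1)}$ as $n\to\infty$.
\end{theorem}

The last assertion is known \cite{LiSh1}, but it comes out of the proof. We first obtain the bound with an extra factor $|H|^{o(1)}$ and then remove that factor.

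We keep the notation $a=a'b$. Implied constants depend only on $a$, and $u\lesssim v$ means $u\le q^{O(n\log n)}v$.

For a connected reductive group with Frobenius map $F$, maximal torus $\cT$, and Weyl group $W$, we index the finite tori $T_w=\cT^w$, their Deligne--Lusztig characters $R_w(\theta)$, and their Green functions $Q_w$ by the elements $w$ of the coset $WF$. Each $w$ acts on the cocharacter lattice as $q\bar w$, with $\bar w$ of finite order. If $w$ normalizes a reflection subgroup $U$, we extend each $w$-invariant $E\in\Irr(U)$ to $U\langle\bar w\rangle$. The resulting trace functions, also written $E$, form an orthonormal basis of the class functions on $Uw$.

A class function is \emph{uniform} if it is a linear combination of Deligne--Lusztig characters. By a theorem of Geck \cite[Theorem 2.14]{Ge}, the characteristic function of the set of rational points of any $F$-stable conjugacy class is uniform, for all $p$ and $q$.

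\subsection{Narrow representations of Weyl groups}
Call an irreducible representation of a Weyl group \emph{narrow} if no parabolic subgroup of type $A_b$ fixes a non-zero vector in it.

\begin{lem}\label{narrow}
Let $\cC$ be connected reductive with Weyl group $U$, and let $\iota$ be the characteristic function of $\{u\in\cC^F\mid u^b=1\}$. Then the function $f(w)=|T_w|\langle\iota,Q_w\rangle$ on $UF$ is a linear combination of the trace functions of narrow representations.
\end{lem}

\begin{proof}
By Geck's theorem, $\iota$ is a combination of Green functions. Their orthogonality relations give $\iota=|U|^{-1}\sum_wf(w)Q_w$. So if $f=\sum c_EE$, then $\iota=\sum c_EQ_E$, where $Q_E=|U|^{-1}\sum_wE(w)Q_w$.

The Springer correspondence attaches to $E$ a unipotent class $\cO_E$. The function $Q_E$ vanishes outside the closure of $\cO_E$, and the $Q_E$ with $\cO_E=\cO$ have linearly independent restrictions to $\cO^F$. These facts hold for all $p$ and $q$; see \cite[\S24]{Lu2} and \cite[\S2.8]{GM}. Consequently $\iota$ does not vanish on a class which is maximal among the $\cO_E$ with $c_E\ne0$. Hence $u^b=1$ on the closure of every such $\cO_E$.

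It remains to see that this last property forces $E$ to be narrow. The statement does not involve $F$, so we may use a split Frobenius map. Let $\mathcal L$ be a standard Levi subgroup of type $A_b$, with Weyl group $U'$, and let $u\in\mathcal L^F$ be regular unipotent. The Harish-Chandra restriction of $Q_E$ is the analogous function for $E|_{U'}$. All Green functions of $\mathcal L$ take the value $1$ at $u$, so this restriction takes the value $\dim E^{U'}$ at $u$. If that value is non-zero, then some element of the parabolic subgroup lying over $u$ belongs to the closure of $\cO_E$. Then $u^b=1$, which is false for a Jordan block of size $b+1$.
\end{proof}

Let $\Phi$ be an irreducible classical root system of rank $n$, in its usual coordinates. A \emph{subsystem} is a subset $\Psi$ stable under its own reflections, which generate a group $W(\Psi)$. Let $\Sym^i$ be the $i$th symmetric power of the reflection representation, possibly enlarged by a trivial summand. For $E\in\Irr(W(\Psi))$, let $\val E$ be the least $i$ such that $E$ occurs in $\Sym^i$.

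The irreducible representations of $\SSS_m$ are the $E_\xi$, labeled by partitions. Those of the Weyl group of type $B_m$ are the $E_{\xi,\eta}$, labeled by pairs of partitions. Those of type $D_m$ are the constituents of the restrictions of the $E_{\xi,\eta}$, and any two constituents of the same restriction are conjugate under a sign change. By \cite[\S\S5.4--5.6]{GP},
\begin{equation}\label{val}
\val E=\begin{cases}\frac12\sum_k\xi_k'^2+O(m)&\text{for }\SSS_m,\\ \sum_k\xi_k'^2+\sum_k\eta_k'^2+O(m)&\text{in types }B_m,\ D_m.\end{cases}
\end{equation}
Tensoring with $\sgn$ transposes the partitions, and interchanges $\xi$ and $\eta$.

\begin{lem}\label{vanishing}
Let $v$ be a homomorphism from $\Z\Phi$ to a cyclic group of order $a'$, and let $\Phi_v=\Phi\cap\ker v$. Let $\Phi_1$ be a subsystem, let $E\in\Irr(W(\Phi_1))$, and let $E'\in\Irr(W(\Phi_v))$ be narrow. If $W(\Phi_1\cap\Phi_v)$ fixes a non-zero vector in $E\otimes E'\otimes\Sym^i$, then
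$$i\ge\frac{\val(E\otimes\sgn)}a-O(n).$$
\end{lem}

\begin{proof}
Let $\Phi_0\subseteq\Phi$ consist of the roots of the form $\pm e_j\pm e_k$. A subsystem of $\Phi_0$ is a union of \emph{blocks} on disjoint sets of coordinates. A block on $m\ge2$ coordinates is either of type $D_m$ or, after sign changes, the standard system of type $A_{m-1}$. Likewise, $W(\Phi_1)$ is a product of groups of types $A$, $B$, and $D$ on disjoint sets of coordinates.

\emph{Step 1.} There is a subsystem $\Psi\subseteq\Phi_1\cap\Phi_0$ with $E^{W(\Psi)}\ne0$ and $|\Psi|/2\ge\val(E\otimes\sgn)-O(n)$. Indeed, for a factor $E_\xi$ of $E$, take blocks of type $A$ on $\xi_1,\xi_2,\ldots$ coordinates. For a factor coming from $E_{\xi,\eta}$, take blocks of type $D$ on $\xi_1,\xi_2,\ldots,\eta_1,\eta_2,\ldots$ coordinates. The construction of $E_{\xi,\eta}$ by induction supplies a fixed vector. In type $D$ each constituent has one, because sign changes normalize $W(\Psi)$. The inequality follows from \eqref{val}.

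Thus $E$ occurs in the permutation representation on $W(\Phi_1)/W(\Psi)$. By Mackey's formula, after replacing $\Psi$ by a $W(\Phi_1)$-conjugate, the group $W(\Psi')$ of $\Psi':=\Psi\cap\Phi_v$ fixes a non-zero vector in $E'\otimes\Sym^i$.

\emph{Step 2.} We have $|\Psi'|\ge|\Psi|/a'-O(n)$. For a block of $\Psi$ on $m$ coordinates, let $\Omega$ be the set of $m$ suitably signed vectors $e_j$ in type $A$, or of all $2m$ vectors $\pm e_j$ in type $D$. Differences of elements of $\Omega$ lie in $\Z\Phi$. By the Cauchy--Schwarz inequality, at least $|\Omega|^2/a'$ ordered pairs have their difference in $\ker v$. All but $O(m)$ of the differences are roots of the block. Each root arises once in type $A$ and twice in type $D$, which proves the claim.

\emph{Step 3.} We have $i\ge|\Psi'|/2b-O(n)$. Some irreducible constituent $\boxtimes_kE_k$ of $E'|_{W(\Psi')}$ occurs in $\Sym^i$, where $k$ indexes the blocks of $\Psi'$. So $i\ge\sum_k\val E_k$.

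A copy of $\SSS_{b+1}$ permuting $b+1$ signed coordinates within a block is parabolic in $W(\Phi_v)$, and so it fixes no non-zero vector of $E_k$. If $E_k=E_\xi$, this means that $\xi_1\le b$. If $E_k$ comes from $E_{\xi,\eta}$, it gives $\xi_1+\eta_1\le b$, since the restriction of $E_{\xi,\eta}$ to $\SSS_m$ contains $E_{\xi+\eta}$. In either case there are at most $b$ columns altogether. By \eqref{val}, $\val E_k$ is at least $m^2/2b-O(m)$ in type $A$ and $m^2/b-O(m)$ in type $D$. This proves Step 3, and the three steps together prove the lemma.
\end{proof}

\subsection{A first bound}
For large $n$ we can write $H=S/Z$, where $S$ is of simply connected type and $Z$ is central. Choose a connected reductive group $\cG$, with connected center of dimension at most $2$ and simply connected derived group, such that $S=[\cG,\cG]^F$. Let $G=\cG^F$, so that $|G:S|\le(q+1)^2$. Let $\Phi$ be the root system, $N=|\Phi|/2$, and $\Lambda$ the cocharacter lattice of $\cT$. Put
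$$\cX=\{t\in[\cG,\cG]\mid t^a\in Z\},\qquad X=\cX^F.$$
Then $|X|=|Z|\,j_a(H)$. For a character $\chi$ of $S$, let $\chi[X]$ be its mean value on $X$.

\begin{prop}\label{crude}
We have $q^{-2N/a}\lesssim|X|/|G|\lesssim q^{-2N/a}$, and $|\chi[X]|\lesssim\chi(1)^{1/a}$ for all $\chi\in\Irr(S)$.
\end{prop}

\begin{proof}
Let $\varphi$ be the characteristic function of $X$ on $G$. It is uniform, because $\cX$ is a finite union of classes. The main point is to prove that
\begin{equation}\label{L2}
|\langle\varphi,\chi\rangle|\lesssim\|\varphi\|\bigl(q^{-N}\chi(1)\bigr)^{1/a}\qquad\text{for }\chi\in\Irr(G).
\end{equation}
Note that $|W|$, $|T_w|$, and $|\cT\cap\cX|\le|Z|a^n$ are all $\lesssim1$.

We use Lusztig's classification \cite[4.23, 4.26]{Lu1}; see also \cite[\S4.2]{GM}. It attaches to $\chi$ a character $s$ of $\Lambda$ of finite order prime to $p$. The stabilizer of $s$ in $W$ is $W_s=W(\Phi_s)$, where $\Phi_s=\{\alpha\mid s(\alpha^\vee)=1\}$. The elements $w\in WF$ fixing $s$ form a coset $W_sw_s$, and for each of them $s$ induces a character $\theta_w$ of $T_w\cong\Lambda/(w-1)\Lambda$. The uniform projection of $\chi$ is a combination of the orthonormal functions
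$$R_E=\frac1{|W_s|}\sum_{w\in W_sw_s}E(w)R_w(\theta_w).$$
If $\langle\chi,R_E\rangle\ne0$, then the degree polynomial of $\chi$ has degree $N-\mathbf a(E\otimes\sgn)$, where Lusztig's function $\mathbf a$ is at most $\val$.

The degree polynomial is a power of $q$ times a product of $O(n\log n)$ cyclotomic polynomials, divided by an integer at most $|W|$. The value at $q$ of a cyclotomic polynomial is at least a quarter of its leading term. Hence $q^{N-\val(E\otimes\sgn)}\lesssim\chi(1)$, and \eqref{L2} will follow from
\begin{equation}\label{almost}
|\langle\varphi,R_E\rangle|\lesssim\|\varphi\|\,q^{-\val(E\otimes\sgn)/a}.
\end{equation}

For $v\in\cT$, the centralizer of $v$ is connected, with Weyl group $W_v=W(\Phi_v)$, where $\Phi_v=\{\alpha\mid\alpha(v)=1\}$. If $u$ is a unipotent element commuting with $v$, then $vu\in\cX$ if and only if $v\in\cX$ and $u^b=1$. So the Deligne--Lusztig character formula gives
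\begin{equation}\label{fv}
\langle\varphi,R_w(\theta)\rangle=\frac1{|T_w|}\sum_{v\in T_w\cap\cX}\overline{\theta(v)}f_v(w).
\end{equation}
Here $f_v$ is the function of Lemma~\ref{narrow} for the centralizer of $v$, defined on the $W_v$-coset of elements $w\in WF$ fixing $v$. Since $\|R_w(\theta)\|^2\le|W|$, Fourier inversion on $T_w$ shows that $|f_v(w)|\lesssim\|\varphi\|$. Therefore
$$f_v=\sum_{E'\text{ narrow}}c_{E'}E',\qquad|c_{E'}|\lesssim\|\varphi\|.$$

Fix $v\in\cT\cap\cX$ and put $U=W(\Phi_s\cap\Phi_v)$. The elements $w\in W_sw_s$ fixing $v$ form a union of cosets $Uw$. We claim that $\theta_w(v)$ is constant on each of them. Write $\cT=\Lambda\otimes(\Z_{(p)}/\Z)$ and lift $v$ to $\tilde v\in\Lambda\otimes\Z_{(p)}$, so that $\theta_w(v)=s((w-1)\tilde v)$. Multiplying $w$ on the left by the reflection in $\alpha\in\Phi_s\cap\Phi_v$ changes $(w-1)\tilde v$ by $-\langle\alpha,w\tilde v\rangle\alpha^\vee$. The coefficient is an integer because $\alpha(v)=1$, and $s(\alpha^\vee)=1$. This proves the claim.

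Let $n'=\dim\cT\le n+2$. Then
$$|T_w|^{-1}=q^{-n'}\sum_{i\ge0}q^{-i}\tr(\bar w,\Sym^i).$$
By \eqref{fv}, it follows that $\langle\varphi,R_E\rangle$ is a combination of $\lesssim1$ series
$$\sum_{i\ge0}q^{-i}\sum_{w'\in Uw}\overline{E(w')}E'(w')\tr(\bar w',\Sym^i),$$
with $E'$ narrow and with coefficients $\lesssim\|\varphi\|$. The inner sum vanishes unless $U$ fixes a non-zero vector in $E\otimes E'\otimes\Sym^i$. The values $\alpha(v)$ are $a'$th roots of unity, so Lemma~\ref{vanishing} applies. It shows that the series starts at an index $i_0$ with $\val(E\otimes\sgn)/a-O(n)\le i_0\le N$. Finally,
$$\sum_{i\ge i_0}q^{-i}\dim\Sym^i\le q^{-i_0}(1-1/q)^{-n'}\dim\Sym^{i_0}\lesssim q^{-i_0}.$$
This proves \eqref{almost} and \eqref{L2}.

Since $\|\varphi\|^2=\langle\varphi,1\rangle=|X|/|G|$, the case $\chi=1$ of \eqref{L2} is the upper bound for $|X|$. For the lower bound, let $t$ be a permutation matrix with an even number of $a$-cycles, fewer than $2a$ fixed points, and no other cycles. We take it in $S$ itself in the linear and unitary cases, and in the subgroup $\SL_{n-1}(q)$ of a Levi subgroup otherwise. Then $t$ permutes all but $O(n)$ of the root spaces of a suitable maximal torus in orbits of length $a$. So its centralizer has dimension $d\le2N/a+O(n)$. Every rational form of the identity component of this centralizer has at most $2^{n'}q^d$ points. By Lang's theorem, the geometric class of $t$ has at least $2^{-n'}q^{-d}|G|$ rational points, and all of them lie in $X$.

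Dividing \eqref{L2} by $\|\varphi\|^2$, we conclude that $|\chi[X]|\lesssim\chi(1)^{1/a}$ for $\chi\in\Irr(G)$. As $X$ is stable under $G$-conjugation, Clifford's theorem gives the same bound for $\Irr(S)$.
\end{proof}

\subsection{Removing the extra factor}
We follow the tensor power method of Guralnick, Larsen, and Tiep. Their result \cite[Theorem 1.3]{GLT} states that for each $\epsilon>0$ there is $\gamma>0$, independent of $S$, such that $|\chi(t)|\le\chi(1)^\epsilon$ whenever $\chi\in\Irr(S)$ and the centralizer of $t$ has order at most $|S|^\gamma$.

\begin{proof}[Proof of Theorem~\ref{average}]
A factor $q^{O(n\log n)}$ is $|S|^{o(1)}$, uniformly in $q$. So the estimate for $j_a(H)$ is contained in Proposition~\ref{crude}.

Let $1\ne\chi\in\Irr(S)$, and choose $\gamma$ as above. If $\chi(1)>|S|^{\gamma/8}$, then Proposition~\ref{crude} gives $|\chi[X]|\le\chi(1)^{1/a+o(1)}$. Otherwise let $m\ge1$ be maximal with $\chi(1)^{4m}\le|S|^{\gamma/2}$, so that $|S|<\chi(1)^{16m/\gamma}$. Put $\Theta=(\chi\bar\chi)^m$.

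The number of classes of $S$ is at most $27.2\,q^n$ \cite{FG}, which is less than $|S|^{\gamma/2}$ for large $n$. Separating the classes according to the size of their centralizers, we get
$$\langle\Theta,\Theta\rangle\le\chi(1)^{4m\epsilon}+|S|^{\gamma/2}|S|^{-\gamma}\chi(1)^{4m}\le2\chi(1)^{4m\epsilon}.$$
The character $\Theta$ has at most $\langle\Theta,\Theta\rangle$ irreducible constituents, counted with multiplicity, and each has degree at most $\chi(1)^{2m}$. H\"older's inequality and Proposition~\ref{crude} give
$$|\chi[X]|^{2m}\le\Theta[X]\le|S|^{o(1)}\chi(1)^{4m\epsilon+2m/a}.$$
Thus $|\chi[X]|\le\chi(1)^{1/a+2\epsilon+o(1)}$. If $\chi$ is a character of $H$, then $\chi[X]=\nu_a(\chi)/j_a(H)$. Since $\epsilon$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Classical}]
Apply Theorem~\ref{average} to each $a_i$, with $r\epsilon\le\kappa/2$. By \eqref{Hurwitz}, for large rank,
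$$\left|\frac{|\Hom(\Gamma,H)|}{|H|^{2g-1}\prod_ij_{a_i}(H)}-1\right|\le\sum_{1\ne\chi\in\Irr(H)}\chi(1)^{-\kappa/2}.$$
The right side tends to $0$ as the rank tends to infinity \cite[Theorem 1.2]{LiSh2}. The second equality follows from the estimate for $j_a(H)$.

For non-oriented $\Gamma$, formula \eqref{Hurwitz} holds with $g$ in place of $2g$ and with each term multiplied by the $g$th power of the Frobenius--Schur indicator of $\chi$ \cite[Proposition 3.2]{LiSh1}. The indicator is $0$ or $\pm1$, and it is $1$ for the trivial character, so the same argument applies.
\end{proof}

\end{document}
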